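\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\sums}{\mathop{{\sum}^{*}}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\let\ve=\varepsilon
\let\vp=\varphi
\let\ol=\overline

\begin{document}
\title[Non-vanishing past one half]{Central non-vanishing of Dirichlet $L$-functions: past one half for cube-free moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $L(\frac12,\chi)\ne0$ for at least $50.1\%$ of the primitive characters to any large cube-free modulus, and for at least $38.6\%$ of those to an arbitrary large modulus.
\end{abstract}
\maketitle

\section{Introduction}
A central zero of an $L$-function is expected to have an arithmetic explanation, and Dirichlet $L$-functions are expected to have no central zeros. This conjecture is open. For $q\not\equiv2\pmod 4$, progress is measured by
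\[
\kappa(q)=\frac1{\vp^*(q)}\#\{\chi \text{ primitive modulo } q:\ L(\tfrac12,\chi)\neq0\}.
\]
The standard tool is a mollifier $M(\chi)$, a Dirichlet polynomial imitating $1/L(\frac12,\chi)$. If $Z(\chi)$ is either $L(\frac12,\chi)M(\chi)$ or its real part, then
\begin{equation}\label{CS}
\kappa(q)\ge \frac{|\sums_\chi Z(\chi)|^2}{\vp^*(q)\sums_\chi |Z(\chi)|^2}.
\end{equation}
A positive proportion is due to Balasubramanian and Murty \cite{BM}. Iwaniec and Sarnak \cite{IS} reached $\frac13-\ve$ with a mollifier of length $q^\theta$, $\theta<\frac12$, and Bui \cite{Bui} reached $0.3411$. For prime $q$, Bui, Pratt, Robles and Zaharescu \cite{BPRZ} evaluated the second moment for $\theta<\frac{51}{101}$. Under the Generalized Riemann Hypothesis, the explicit formula gives $\frac12-\ve$ \cite{Mur}.

\subsection{The two-piece mollifier}
Taking the real part in \eqref{CS} amounts to adding to $M$ a second piece involving the root number. Michel and VanderKam \cite{MV} used this idea of Soundararajan \cite{Sou}. Pieces $M_1,M_2$ of lengths $q^{\theta_1},q^{\theta_2}$ lead to the proportion $(\theta_1+\theta_2)/(1+\theta_1+\theta_2)$. The main difficulty is the cross term, which is the mean of $L(\frac12,\chi)^2M_1M_2$. For prime $q$, estimates for this term gave $\frac38-\ve$ (Khan and Ngo \cite{KN}) and then $\frac5{13}-\ve$ (Khan, Mili\'cevi\'c and Ngo \cite{KMN}).

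\subsection{Work on composite moduli}
Leung \cite{Leu} obtained $0.359$ for smooth square-free $q$, and Qin and Wu \cite{QW} obtained $\frac7{19}-\ve$ for all $q$. Durkan and Pearce-Crump \cite{DPC} recently proved $\frac38-\ve$ for all $q$. They also obtained $\frac5{13}-\ve$ when the powerful part of $q$ is at most $q^{1/2}$, and $\frac25-\ve$ for certain moduli $rp^2$.

\subsection{Main results}
Let $\tilde q=\prod_{p^j\Vert q,\,j\ge3}p^j$ be the cube-full part of $q$.

\begin{theorem}\label{main}
There is an absolute constant $\delta_0>0$ such that, for all sufficiently large $q\not\equiv2\pmod4$,
\begin{enumerate}
\item[(i)] $\kappa(q)\ge0.501$ if $\tilde q\le q^{\delta_0}$, in particular if $q$ is cube-free;
\item[(ii)] $\kappa(q)\ge0.386$ without any condition on $\tilde q$.
\end{enumerate}
Both bounds hold for even and odd characters separately.
\end{theorem}

The theorem is unconditional. The hypothesis in (i) fails for only $O(Q^{1-2\delta_0/3})$ moduli $q\le Q$. The constant in (ii) exceeds $\frac5{13}$.

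The proof has three parts. First, we evaluate the second moment for $\theta<\frac{11}{21}$ and every $q$, following the plan of \cite{BPRZ} and factoring the M\"obius function. Second, for $q$ as in (i), we evaluate the cross term for $\theta_1+\theta_2<1$, which by itself would give $\frac12-\ve$. Third, beyond that range we bound the cross term instead of evaluating it. We write $(\Re LM)^2=|LM|^2-(\Im LM)^2$ and bound the last mean square from below by testing against a short Dirichlet polynomial, in the manner of Rudnick and Soundararajan \cite{RS}.

The second part rests on the following estimate for the Kloosterman sums $S(a,b;q)=\sums_{x \bmod q}e((ax+b\bar x)/q)$.

\begin{theorem}\label{bil}
For each $0<\eta<1$ there is $\delta>0$ such that, for all $q$, all $(c,q)=1$, all $X\le q^{1-\eta}/\tilde q$ and all complex $\alpha_m,\beta_n$,
\[
\sums_{m,n\le X}\alpha_m\beta_nS(cn\bar m,1;q)\ll_\eta q^{1-\delta}\|\alpha\|_2\|\beta\|_2 .
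\]
\end{theorem}

The kernel is invariant under $(m,n)\mapsto(\ell m,\ell n)$, so one large singular value produces many. The trace of a high power shows that there are few. Comparing a multiplicity with a trace goes back to Sarnak and Xue \cite{SX}. For related uses of amplification and of traces of Kloosterman matrices, see \cite{DFI,BP}.

We do not obtain (i) for every modulus. Modulo $p^3$, degenerate stationary points make some of our traces large, and we cannot show that these are rare enough.

\subsection{Notation}
Fix $\mathfrak a\in\{0,1\}$. We write $\E$ for $2/\vp^*(q)$ times the sum over primitive $\chi$ with $\chi(-1)=(-1)^{\mathfrak a}$, so that $\E1=1+o(1)$. Recall that $\vp^*(q)\gg q/\log q$. Put $L=L(\frac12,\chi)$ and $\epsilon_\chi=\tau(\chi)/(i^{\mathfrak a}\sqrt q)$. A star restricts a sum to primitive characters or to integers coprime to $q$.

A \emph{profile} is a fixed real function $P\in C_c^\infty(\mathbb R)$. It has \emph{length} $\theta$ if it vanishes on $[\theta,\infty)$. We put
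\[
M_P=\sum_m\frac{\mu(m)\chi(m)}{\sqrt m}P(\log_qm),\qquad \lambda_P(n)=\sum_{m\mid n}\mu(m)P(\log_qm).
\]
In Sections 2--5 we fix $0<\eta<\frac1{100}$ and set $\theta=\frac{11}{21}-\eta$. The number $\ve>0$ is arbitrarily small, $\delta>0$ depends only on $\eta$, and both may change between occurrences. Tails of size $O(q^{-100})$ are discarded.

\section{The proof of Theorem \ref{main}}

\begin{proposition}\label{P1}
For profiles $P,Q$ of length $\theta$,
\[
\E LM_P=P(0)+o(1),\qquad \E|L|^2M_P\ol{M_Q}=P(0)Q(0)+\int_0^\infty P'Q'+o(1).
\]
\end{proposition}

\begin{proposition}\label{P2}
If the lengths of $P,Q$ have sum at most $1-\eta$ and $\tilde q\le q^{\eta/4}$, then $\E L^2M_PM_Q=P(0)Q(0)+o(1)$.
\end{proposition}

\begin{proposition}\label{P3}
For a profile $P$ of length $\theta$,
\[
\E(\Im LM_P)^2\ge\frac12\int_0^\infty P'(a)^2(b-a)\,da+o(1)
\]
with $b=\frac{37}{63}$. If $\tilde q\le q^{\eta/4}$ and $P$ is constant on $[0,\frac{10}{21}]$, one may take
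\[
b=\frac9{14}+c_0,\qquad c_0=\frac{5\log2-3\log^22}{135}=0.014995\ldots.
\]
\end{proposition}

These are proved in Sections \ref{second} and \ref{cross}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $P=P_0+P_1$, where $P_0$ has length $\frac{10}{21}$ and $P_1$ has length $\theta$. For (i), assume that $\tilde q\le q^{\eta/4}$ and that $P_1$ is constant on $[0,\frac{10}{21}]$. For (ii), take $P_0=0$. Put $Y_i=LM_{P_i}-P_i(0)$ and
\[
Z=\Re LM_P=P(0)+\Re Y_0+\Re Y_1 .
\]
Since $2\Re x\,\Re y=\Re(x\bar y+xy)$, Propositions \ref{P1} and \ref{P2} give, up to $o(1)$,
\[
\E Y_i=0,\qquad \E(\Re Y_0)^2=\frac12\int_0^\infty P_0'^2,\qquad \E\,\Re Y_0\Re Y_1=0 .
\]
Apply Propositions \ref{P1} and \ref{P3} to $(\Re Y_1)^2=|Y_1|^2-(\Im Y_1)^2$. We obtain $\E Z^2\le P(0)^2+\mathcal V+o(1)$, where
\[
\mathcal V=\frac12\int_0^\infty P_0'^2+\int_0^\infty P_1'(a)^2\Big(1-\frac{b-a}2\Big)da .
\]
By Cauchy--Schwarz, the non-vanishing proportion in our parity class is at least $P(0)^2/(P(0)^2+\mathcal V)+o(1)$.

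For small $\eta$, the derivatives $P_i'$ can be made as close as we wish in $L^2(0,\infty)$ to the functions below. In both cases $P(0)$ and $\mathcal V$ approach the same number $\Theta$.

For (i), take $-P_0'=2$ on $[0,\frac{10}{21}]$ and $-P_1'=t:=(\frac{13}{14}-\frac{c_0}2)^{-1}$ on $[\frac{10}{21},\frac{11}{21}]$. Then
\[
\Theta=\frac{20+t}{21}=1.00408\ldots,\qquad\frac\Theta{1+\Theta}=0.50101\ldots.
\]
For (ii), take $-P_1'(a)=(1-\frac{b-a}2)^{-1}$ on $[0,\frac{11}{21}]$. Then
\[
\Theta=2\log\frac{122}{89}=0.6307\ldots,\qquad\frac\Theta{1+\Theta}=0.3867\ldots.
\]
The theorem follows with $\delta_0=\eta/4$.
\end{proof}

\section{Mean values of Dirichlet polynomials}
A \emph{polynomial of size $X$} is a sum $X^{-1/2}\sums_{n\le q^\ve X}a(n)\chi(n)$ with $a(n)\ll q^\ve$. Sizes multiply under products. If $A,B$ have coefficient sequences $\alpha,\beta$, put $\langle A,B\rangle=\sums_n\alpha(n)\ol{\beta(n)}$.

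For $(y,q)=1$, M\"obius inversion over conductors gives the standard identities
\begin{align}
\sums_\chi\chi(y)&=\sum_{d\mid(q,y-1)}\mu(q/d)\vp(d),\label{o0}\\
\sums_\chi\tau(\chi)\bar\chi(y)&=\sum\mu^2(q_1)\vp(q_2)e(y\bar q_1/q_2),\label{o1}\\
\sums_\chi\tau(\chi)^2\bar\chi(y)&=\sum\mu(q_1)\vp(q_2)S(y\bar q_1^2,1;q_2).\label{o2}
\end{align}
The last two sums run over $q=q_1q_2$ with $(q_1,q_2)=1$. Parity is detected by using both $y$ and $-y$. There are $O(XX'/d)$ pairs $m\le X$, $n\le X'$ with $m\equiv\pm n\pmod d$ and $m\ne\pm n$. Hence, for $A,B$ of sizes $X,X'$,
\begin{equation}\label{triv}
\E A\bar B=\langle A,B\rangle+O(q^{-1+\ve}(XX')^{1/2}).
\end{equation}

Let $W(x)$ be the multiple of $(2\pi x^4-3x^2)e^{-\pi x^2}$ (if $\mathfrak a=0$) or of $xe^{-\pi x^2}$ (if $\mathfrak a=1$) whose Mellin transform satisfies $\widetilde W(\frac12)=1$. Then $\widehat W=i^{-\mathfrak a}W$ and $W(0)=0$. Put $\Sigma(N)=N^{-1/2}\sum_{n\ge1}\chi(n)W(n/N)$. Poisson summation and Mellin transformation give
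\begin{equation}\label{fe}
\Sigma(N)=\epsilon_\chi\ol{\Sigma(q/N)},\qquad L=\int_0^\infty\Sigma(N)\frac{dN}N .
\end{equation}
The integral may be restricted to $q^{-\ve}\le N\le q^{1+\ve}$.

We call $N^{-1/2}\sum\chi(n)w(n/N)$ \emph{smooth} if $w=W$, or if $w$ is supported in $[\frac12,2]$ with $w^{(j)}\ll_j q^{j\ve}$. By Poisson summation, it equals $\epsilon_\chi$ times the conjugate of a polynomial of size $q/N$.

We use three further standard facts. Weil's bound and completion give
\begin{equation}\label{weil}
\sum_{x\le X,\ (x,c)=1}e(n\bar x/c)\ll c^{1/2+\ve}+X(n,c)/c .
\end{equation}
The prime number theorem gives, for $x\ge q^{1/5}$ and $n\le q^3$,
\begin{equation}\label{pnt}
\sum_{m\le x,\ (m,n)=1}\mu(m)=\sum_{e\mid n^\infty}\sum_{m\le x/e}\mu(m)\ll_Ax(\log q)^{-A}.
\end{equation}
Finally, let $\mu_0$ be the restriction of $\mu$ to $[1,q^{1/7}]$. Heath-Brown's identity \cite[\S13.3]{IK} states that on $[1,q^{4/7}]$,
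\begin{equation}\label{HB}
\mu=\sum_{j=1}^4(-1)^{j-1}\binom4j\mu_0^{*j}*1^{*(j-1)} .
\end{equation}
We always follow it by smooth dyadic partitions and Mellin inversion. At a cost of $q^\ve$, this replaces a smoothly weighted M\"obius variable by at most seven variables with separate bounded weights. Those of size at least $q^{1/6}$ have smooth weights.

The next lemma adapts \cite[Proposition 3.2]{BPRZ} to general moduli.

\begin{lemma}\label{ratio}
Let $C,A$ have sizes $X\ll q^{1-\eta}$ and $M\ll Nq^{-\eta}$, where $N\le q^{1+\ve}$. Then
$\E C\ol{A\Sigma(N)}=\langle C,A\Sigma(N)\rangle+O(q^{-\delta})$.
\end{lemma}
\begin{proof}
By \eqref{triv} we may assume $XMN>q^{2-\eta/2}$. The inner product is then $\ll q^\ve(X/MN)^{1/2}\ll q^{-\delta}$. Put $H=q/N$, so that $HM\ll q^{1-\eta}$ and $H/M\ll q^{-\eta/2}$. By \eqref{fe} and \eqref{o1}, it suffices to bound
\[
\mathcal S=\frac{q_2}{q^{3/2}(XHM)^{1/2}}\sums_{x,h,m}\alpha_x\beta_{h,m}e\Big(\frac{\pm xh\,\ol{q_1m}}{q_2}\Big).
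\]
Here, up to factors $q^\ve$, the coefficients are bounded and $x\le X$, $h\le H$, $m\le M$.

Let $U=q^{\eta/2}$. Apply Cauchy--Schwarz in $x$ and insert a non-negative majorant $\Phi(xU/q)$ with $\widehat\Phi$ supported in $[-1,1]$. Poisson summation gives $|\mathcal S|^2\ll q^\ve q_1^{-2}\mathcal N/(UHM)$, where $\mathcal N$ counts the solutions of
\[
h\bar m-h'\ol{m'}\equiv u\pmod{q_2},\qquad |u|\le U,\quad q_1\mid u .
\]
The divisor bound gives $O(q^\ve HM(1+HM/q_2))$ solutions with $u=0$. For $u\ne0$, write $umm'+h'm-hm'=q_2j$, so that $j\ll q^\ve UM^2/q_2$ and
\[
(um-h)(um'+h')=uq_2j-hh'.
\]
Neither factor vanishes, because $h,h'$ are units modulo $q_2>1$. Thus $u,j,h,h'$ leave $O(q^\ve)$ choices of $m,m'$, and there are $O(q^\ve UH^2(1+UM^2/q_2))$ such solutions. Therefore
\[
|\mathcal S|^2\ll q^\ve(U^{-1}+H/M+UHM/q)\ll q^{-\eta/2+\ve}.\qedhere
\]
\end{proof}

Main terms are computed by the Fourier method used for sieve weights in \cite{Pol}.

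\begin{lemma}\label{MT}
Let $c_q\ll\log\log q$. Uniformly for profiles $P,Q,\psi$ in a bounded subset of $C_c^\infty(\mathbb R)$,
\begin{multline}\label{MT1}
\frac{\vp(q)}q\sums_{m_1,m_2}\frac{\mu(m_1)\mu(m_2)P(\log_qm_1)Q(\log_qm_2)}{[m_1,m_2]}\Big(\log\frac{q(m_1,m_2)^2}{m_1m_2}+c_q\Big)\\
=P(0)Q(0)+\int_0^\infty P'Q'+o(1),
\end{multline}
and
\begin{equation}\label{MT2}
\sums_{n>1}\frac{\lambda_P(n)^2}n\psi(\log_qn)=\int_0^\infty P'(a)^2\int_a^\infty\psi(y)\,dy\,da+o(1).
\end{equation}
\end{lemma}
\begin{proof}
Write each profile as an integral of $e^{-(1+i\xi_j)a}$ against a rapidly decreasing function of $\xi_j$, and put $z_j=(1+i\xi_j)/\log q$. Let $\zeta_q$ be $\zeta$ with the Euler factors at $p\mid q$ removed, and let
\[
\mathcal Z(s_1,s_2,s_3)=\prod_{p\nmid q}(1-p^{-1-s_1}-p^{-1-s_2}+p^{-1-s_3}).
\]
The two sums, with $n=1$ included in the second, become integrals of
\begin{gather*}
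\frac{\vp(q)}q(\partial_s+c_q)\,q^s\mathcal Z(z_1+s,z_2+s,z_1+z_2)\Big|_{s=0},\\
\zeta_q(1+z_3)\mathcal Z(z_1+z_3,z_2+z_3,z_1+z_2+z_3).
\end{gather*}
We compute the derivative by Cauchy's formula on $|s|=1/(2\log q)$. Both expressions are $(\log q)^{O(1)}$, so we may assume $|\xi_j|\le\sqrt{\log q}$. Since $\sum_{p\mid q}\log p/p\ll\log\log q$, in this range we have uniformly
\[
\zeta_q(1+s)\sim\frac{\vp(q)}{qs},\qquad \mathcal Z(s_1,s_2,s_3)\sim\frac q{\vp(q)}\frac{s_1s_2}{s_3}.
\]
Up to errors contributing $o(1)$, the two expressions are therefore
\[
1+\frac{z_1z_2\log q}{z_1+z_2},\qquad 1+\frac{z_1z_2}{z_3(z_1+z_2+z_3)}.
\]
Integrating over the $\xi_j$ gives the lemma. The term $1$ in the second expression accounts for $n=1$.
\end{proof}

\section{The mollified second moment}\label{second}
We need a version of the bound of Friedlander and Iwaniec \cite{FI} for Kloosterman fractions.

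\begin{lemma}\label{frac}
Let $f$ be an integer and $1\le f,M,B_1,B_2,R,S\le q^{O(1)}$. For each $m\asymp M$ let
\[
\mathcal T_m=\sum_{\substack{0<|b_1|\le B_1,\ r\le R\\ 0<|b_2|\le B_2,\ s\le S\\(rs,fm)=1}}\alpha_{b_1,r}\beta_{b_2,s}\,e\Big(\frac{c\,b_1b_2\ol{rs}}{fm}\Big).
\]
Here the unit $c$ and the bounded coefficients may depend on $m$. With $X=B_1R$ and $Y=B_2S$,
\[
\frac1M\sum_m|\mathcal T_m|\ll q^\ve X^{1/2}Y^{3/4}\Big(f+\frac YM\Big)^{1/4}\Big(M+\frac{MB_1}R+X^2\Big)^{1/4}.
\]
\end{lemma}
\begin{proof}
The congruence $b_2s'\equiv b_2's\pmod{fm}$ has $O(q^\ve Y(1+Y/fm))$ solutions. Grouping by $b_2\bar s$ and applying H\"older's inequality gives
\begin{equation}\label{holder}
|\mathcal T_m|^4\ll q^\ve Y^3(fm+Y)\mathcal E(fm).
\end{equation}
Here $\mathcal E(fm)$ counts the solutions of $a_1/r_1+a_2/r_2\equiv a_3/r_3+a_4/r_4\pmod{fm}$ with $0<|a_i|\le B_1$, $r_i\le R$. If the two sides differ as rational numbers, they are congruent for $O(q^\ve)$ values of $m$. So it suffices to show that there are $O(q^\ve(B_1^2R^2+B_1^3R))$ rational solutions.

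The fourth root of this count is subadditive in the multiset of fractions. Splitting by $(a,r)$ and dyadically, we may assume that the fractions are reduced and $r_i\asymp R$. Write $g=(r_1,r_2)$, $r_i=gr_i'$ and $e=(a_1r_2'+a_2r_1',g)$. Then $(e,r_1'r_2')=1$, and $a_1/r_1+a_2/r_2$ has denominator $gr_1'r_2'/e$.

There are $O(q^\ve R^2G^{-1}B_1(1+B_1/E))$ pairs of fractions with $g\asymp G$ and $e\asymp E$. A given sum arises from $O(q^\ve E(1+B_1G/R))$ of them: choose $e$, then $g,r_1',r_2'$, and then $a_1$ in a class modulo $r_1'$. Multiplying these bounds and using $E\ll G\ll R$ finishes the proof.
\end{proof}

\begin{lemma}\label{block}
Let $A_i=M_i^{-1/2}\sum_m\mu(m)w_i(m/M_i)\chi(m)$, where $M_i\ll q^\theta$ and the $w_i$ are real, supported in $[\frac12,2]$, with bounded derivatives. If $N_i\ge q^{-\ve}$ and $N_1N_2\le q$, then
\[
\E A_1\Sigma(N_1)\ol{A_2\Sigma(N_2)}=\langle A_1\Sigma(N_1),A_2\Sigma(N_2)\rangle+O((\log q)^{-5}).
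\]
\end{lemma}
\begin{proof}
Put $T=q^{1/21}$, so that $M_i\ll T^{11}q^{-\eta}$. By symmetry assume $M_1N_1\le M_2N_2$. By \eqref{triv} and Lemma \ref{ratio} we may also assume $M_1M_2N_1N_2>q^{2-\eta}$ and $N_2\le T^{11}$. Hence
\begin{equation}\label{ranges}
M_i\gg T^{10},\qquad K:=\frac{M_2N_2}q\ll T,\qquad H:=\frac{M_2}{N_1}\ll M_1T^{-9}\ll T^2 .
\end{equation}
By \eqref{o0}, the mean is $\vp^*(q)^{-1}\sum_{d\mid q}\mu(q/d)\vp(d)\mathcal S_d$, where
\[
\mathcal S_d=\frac1{2(M_1M_2N_1N_2)^{1/2}}\sums_{\substack{m_i\ge1,\ n_i\in\mathbb Z\\ m_1n_1\equiv m_2n_2\ (d)}}\ \prod_{i=1}^2\mu(m_i)w_i\Big(\frac{m_i}{M_i}\Big)W\Big(\frac{n_i}{N_i}\Big).
\]
The terms with $m_1n_1=m_2n_2$ give the inner product. We bound the others.

\emph{Small $d$.} Suppose $d\le q/T$. Express $\vp(d)\mathcal S_d$ by characters modulo $d$, group them by their conductor $d^*$, and remove $(n_i,q)=1$ by M\"obius inversion. The functional equation \eqref{fe} modulo $d^*$, which also holds for $d^*=1$, reduces each $n_i$-sum to size at most $\sqrt d$. Cauchy--Schwarz and orthogonality then give
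\[
\vp(d)\mathcal S_d\ll q^\ve(d+q^\theta\sqrt d)\ll q^{1-\eta+\ve}.
\]
The diagonal terms obey the same bound. So assume from now on that $\rho:=q/d<T$.

\emph{Poisson summation.} Given the congruence, $(n_1n_2,q)=1$ is detected by summing $\mu(e_0)\mu(e_1)\mu(e_2)$ over $e_0\mid d$ and $e_1,e_2\mid\rho$ coprime to $d$, subject to $e_0e_i\mid n_i$. Put
\[
g=(m_1,m_2),\quad f_i=e_i/(e_1,e_2),\quad \rho'=e_0e_1f_2,\quad d'=(e_1,e_2)d,
\]
and replace $m_i,n_i$ by $gm_i,e_0e_in_i$. The off-diagonal terms satisfy
\[
f_2m_2n_2-f_1m_1n_1=kd/e_0,\qquad k\neq0 .
\]
They are negligible unless $|k|\le K^*:=q^\ve\rho K/g$. In particular we may assume $g\le q^\ve T^2$. By Poisson summation, the sum of the two $W$-factors over $n_1,n_2$ is
\begin{multline}\label{poi}
\frac{N_1}{\rho'm_2}\sum_he\Big(-\frac{(d/e_0)hk\,\ol{f_1m_1}}{f_2m_2}\Big)\\
\times\int_{\mathbb R}W(x)W\Big(\frac{m_1N_1x+d'k}{m_2N_2}\Big)e\Big(-\frac{hN_1x}{\rho'm_2}\Big)dx .
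\end{multline}
Only $|h|\le H^*:=q^\ve\rho'H/g$ matters.

\emph{The zero frequency.} Since $\int W=0$, the sum $\sum_{k\ne0}W(\alpha+k/y)$ is bounded uniformly in $\alpha\in\mathbb R$ and $y>0$, and the same holds for $W'$. So the integral with $h=0$, summed over all $k\ne0$, is a function $I(m_1)$ with $I,\,m_1I'\ll1$. Apply \eqref{pnt} to the sum over $m_1\asymp M_1/g$. The contribution to $\mathcal S_d$ is $O((\rho'g)^{-1}(\log q)^{-A})$. Summing over $g,e_i,d$ costs a fixed power of $\log q$.

\emph{The other frequencies.} Separate $m_1$ from $k$ by Fourier inversion of the second $W$ in \eqref{poi}. For given $d,e_i,g$, the contribution to the mean is
\begin{equation}\label{contr}
\ll\frac{q^\ve}{\rho\rho'}\Big(\frac{M_2}{qHKM_1}\Big)^{1/2}\frac g{M_2}\sum_{m_2\asymp M_2/g}|\mathcal T_{m_2}|.
\end{equation}
Here $\mathcal T_{m_2}$ is the sum of the Kloosterman fraction in \eqref{poi} over $0<|h|\le H^*$, $0<|k|\le K^*$ and $m_1\asymp M_1/g$ coprime to $qgm_2$. The variables $h,k$ have separate bounded weights, and $m_1$ has weight $\mu(m_1)$ times a smooth function.

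Apply \eqref{HB} to $m_1$. If no subproduct of the factors has size in $[T^3,T^6]$, then the factors below $T^3$ have product below $T^3$. There is then just one other factor, and it is smooth.

In that case apply \eqref{weil} to the smooth factor, after removing the extra coprimality conditions. Since $f_2m_2\ll T^{12}$ and $M_1/M_2\ll T$, we get $\mathcal T_{m_2}\ll q^\ve H^*K^*T^9$. By \eqref{ranges}, the expression \eqref{contr} is $\ll q^\ve g^{-2}(M_2/q)^{1/2}T^5$.

Otherwise a subproduct has size $R\in[T^3,T^6]$. Apply Lemma \ref{frac} with $f=f_2$, $M=M_2/g$, $S\asymp M_1/(gR)$ and
\[
(B_1,B_2)=(H^*,K^*),\quad(K^*,H^*),\quad(1,H^*K^*),
\]
according as $R$ lies in $[T^3,T^4]$, $[T^4,T^5]$ or $[T^5,T^6]$. In these three cases put $X_0=HR$, $KR$, $R$ respectively, and let $Y_0=HKM_1/X_0$. By \eqref{ranges}, we always have $X_0\ll T^6$, $Y_0\ll T^9$ and $X_0Y_0\ll T^{14}$.

Up to factors $q^\ve$, we have $X\ll\rho_1X_0$, $B_1/R\ll\rho_1$ and $Y\ll\rho_2Y_0/g^2$, where $\rho_1\rho_2=\rho\rho'$ and $\rho_2\ge f_2$. In particular $f+Y/M\ll q^\ve\rho_2$. So \eqref{contr} is
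\[
\ll q^\ve g^{-3/2}(M_2/q)^{1/2}\big(Y_0M_2+Y_0X_0^2\big)^{1/4}\ll q^\ve g^{-3/2}(M_2/q)^{1/2}T^5 .
\]
Finally $(M_2/q)^{1/2}T^5\ll q^{-\eta/2}$, and we sum over $g,e_i,d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The first moment follows from \eqref{triv} and \eqref{fe}. By \eqref{fe}, $\Sigma(N_1)\ol{\Sigma(N_2)}$ is invariant under $(N_1,N_2)\mapsto(q/N_2,q/N_1)$. Hence
\[
|L|^2=2\iint_{N_1N_2\le q}\Sigma(N_1)\ol{\Sigma(N_2)}\frac{dN_1dN_2}{N_1N_2}.
\]
By Lemma \ref{block}, the second moment equals, up to $o(1)$,
\[
\sums_{m_1,m_2}\frac{\mu(m_1)\mu(m_2)P(\log_qm_1)Q(\log_qm_2)}{[m_1,m_2]}\,\Omega\Big(\frac{m_1m_2}{(m_1,m_2)^2}\Big),
\]
where
\[
\Omega(y)=\frac1{\pi i}\int_{(1)}\widetilde W(\tfrac12+s)^2\zeta_q(1+2s)(q/y)^s\frac{ds}s .
\]
The pole at $s=0$ contributes $\frac{\vp(q)}q(\log(q/y)+c_q)$ with $c_q\ll\log\log q$. By \eqref{MT1}, this gives the main term.

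Let $\Omega_1$ be the remainder. The line $\Re s=-\frac14$ gives $\Omega_1(y)\ll q^\ve(y/q)^{1/4}$, which suffices for $y\le\sqrt q$. The line $\Re s=-1/\log q$ gives $\Omega_1,\,y\Omega_1'\ll(\log q)^{O(1)}$ for $y\le q^2$. When $y>\sqrt q$, the larger of the numbers $m_i/(m_1,m_2)$ exceeds $q^{1/4}$. Summing over it by \eqref{pnt} and partial summation shows that these terms contribute $o(1)$.
\end{proof}

\section{The cross term and the imaginary part}\label{cross}

\begin{lemma}\label{two}
Suppose $\tilde q\le q^{\eta/4}$. If $A$ has size $O(q^{1-\eta})$ and $B_1,B_2$ are smooth, then $\E AB_1B_2=\langle AB_1B_2,1\rangle+O(q^{-\delta})$.
\end{lemma}
\begin{proof}
If $B_1B_2$ has size at most $q^{1+\eta/2}$, use \eqref{triv}. Otherwise the constant term is negligible, and $B_1B_2=\epsilon_\chi^2\bar B$ with $B$ of size at most $q^{1-\eta/2}$. By \eqref{o2} we must bound
\[
\frac{q_2}{q^2}\sums_{m,n\le X}\alpha_m\beta_nS(\pm\bar q_1^2n\bar m,1;q_2),
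\]
where $X=q^{1-\eta/2+\ve}$ and $\|\alpha\|_2,\|\beta\|_2\ll q^\ve$. By Plancherel's formula this is $\ll q^{\ve-2}q_2(q_2+X)\ll q^\ve/q_1$, which suffices if $q_1\ge q^{\eta/8}$. Otherwise $X\tilde q\le q_2^{1-\eta/9}$, and Theorem \ref{bil} applies modulo $q_2$.
\end{proof}

Proposition \ref{P2} follows on taking $B_i=\Sigma(N_i)$ and integrating. Next we treat first moments with twists longer than $q$.

\begin{lemma}\label{long}
Let $C$ be a product of boundedly many polynomials of sizes $q^{x_i}\ge1$, those with $x_i\ge\frac16$ being smooth. Suppose that $C$ has size $O(q^{1+\sigma-\eta})$. Then $\E LC=\langle C,1\rangle+O(q^{-\delta})$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma=\frac19$;
\item[(b)] $\sigma=\frac16$ and $\tilde q\le q^{\eta/4}$;
\item[(c)] $\sigma=\frac15$, $\tilde q\le q^{\eta/4}$ and $x_1\in[\frac1{20},\frac1{10}]$.
\end{enumerate}
\end{lemma}
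\begin{proof}
Consider $\E\Sigma(N)C$. By \eqref{triv} we may assume that $H=q/N\le q^{\sigma-\eta/2}$ and $\sum x_i\ge\frac9{10}$. The constant term is then negligible, and we must bound $\mathcal B=\E\epsilon_\chi\ol{\Sigma(H)}C$. Split $C$ into factors of sizes $R$ and $X$. Then \eqref{o1} reduces $\mathcal B$ to sums
\[
\mathcal S=\frac{q_2}{q^{3/2}(HRX)^{1/2}}\sums_{h,r,x}\alpha_h\beta_r\gamma_x\,e\Big(\frac{\pm h\,\ol{q_1rx}}{q_2}\Big).
\]
Apply Cauchy--Schwarz in $x$, then \eqref{weil} together with
\[
\sum_{h,r,h',r'}(hr'-h'r,q_2)\ll q^\ve HR(q_2+HR).
\]
This gives $|\mathcal S|^2\ll q^\ve(HRq^{-1/2}+X/q+HRX/q^2)$. So we are done if a subsum of the $x_i$ lies in $[\sigma,\frac12-\sigma]$.

In cases (b) and (c), Lemma \ref{two} applies if some $x_i\ge\sigma$, so assume all $x_i<\sigma$. In case (b), adding the $x_i$ one at a time produces a subsum in $[\frac16,\frac13]$.

In case (c), the same procedure reaches $[\frac15,\frac3{10}]$ if the $x_i\le\frac1{10}$ have total at least $\frac15$. Otherwise two of the $x_i$ lie in $(\frac1{10},\frac15)$. Either their sum is in $[\frac15,\frac3{10}]$, or the larger exceeds $\frac3{20}$ and its sum with $x_1$ is in that interval.

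In case (a), suppose first that we can take $q^{7/18}\le R\le q^{5/9}$. Trivially $\mathcal S\ll q^{1/9+\ve}/q_1$, so we may assume $q_2\ge q^{7/8}$. By a bound of Heath-Brown \cite{HB}, valid for every modulus $q_2\ge R$, the congruence $\bar r_1+\bar r_2\equiv\bar r_3+\bar r_4\pmod{q_2}$ has $O(q^\ve(R^2+R^{7/2}q_2^{-1/2}))$ solutions with $r_i\le R$. H\"older's inequality, as in \eqref{holder}, gives
\[
|\mathcal S|^4\ll q^\ve\frac{HX}q\cdot\frac{R^{3/2}}{q^{1/2}}\ll q^{-\eta+\ve}.
\]
It remains to consider the case where no subsum lies in $[\frac19,\frac59]$. Then one $x_i$ exceeds $\frac34$, and the others have total below $\frac19$. Apply Poisson summation to the long factor. Now $\mathcal B$ is the mean of $\epsilon_\chi^2$ times polynomials and conjugates of total size at most $q^{1/2}$. By \eqref{o2} and Weil's bound, $\mathcal B\ll q^{-1/4+\ve}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
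For a bounded real weight $\varpi$ supported on $n\le q^{71/105}$, put
\[
F=\sum_{n>1}\frac{\lambda_P(n)\varpi(n)\chi(n)}{\sqrt n}.
\]
By \eqref{triv}, $\E F^2=o(1)$ and $\E|F|^2=\sums_{n>1}\lambda_P(n)^2\varpi(n)^2/n+o(1)$. Also
\[
\E LM_P\bar F=\sums_{n>1}\lambda_P(n)^2\varpi(n)/n+o(1).
\]
To see this, insert \eqref{fe} and note that $\theta+\frac{71}{105}=\frac65-\eta$. Then \eqref{triv} applies for $N\le q^{3/4}$, and Lemma \ref{ratio} applies for larger $N$. Suppose that
\begin{equation}\label{orth}
\E LM_PF=o(1).
\end{equation}
Use $2\Im x\,\Im y=\Re(x\bar y-xy)$ in the inequality $\E(\Im LM_P-\Im F)^2\ge0$. This gives
\begin{equation}\label{lower}
\E(\Im LM_P)^2\ge\sums_{n>1}\frac{\lambda_P(n)^2}n\Big(\varpi(n)-\frac{\varpi(n)^2}2\Big)+o(1).
\end{equation}

First take $\varpi(n)=\psi(\log_qn)$, where $0\le\psi\le1$ has length $\frac{37}{63}=\frac{10}9-\frac{11}{21}$. Apply \eqref{HB} to both M\"obius variables in $M_P(F+P(0)\psi(0))$. Lemma \ref{long}(a) and Proposition \ref{P1} give \eqref{orth}. The first assertion follows from \eqref{lower} and \eqref{MT2} on letting $\psi$ approach $1$ on $[0,\frac{37}{63})$.

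For the second assertion, let $\mathcal N(n)$ count the primes $p\mid n$ with $q^{1/20}<p\le q^{1/10}$. Take
\[
\varpi(n)=\psi_1(\log_qn)+\tfrac13\mathcal N(n)\psi_2(\log_qn),
\]
where $0\le\psi_i\le1$, $\psi_1$ has length $\frac9{14}=\frac76-\frac{11}{21}$, and $\psi_2$ is supported in $[\frac9{14},\frac{71}{105}]$. For $p\nmid n$ we have $\lambda_P(pn)=\lambda_{\Delta_pP}(n)$, where $\Delta_pP(a)=P(a)-P(a+\log_qp)$. We use this identity also when $p\mid n$. By \eqref{triv}, this changes $F$ by a polynomial of mean square $O(q^{-1/20+\ve})$, which is harmless by Proposition \ref{P1}. Now \eqref{orth} follows from Lemma \ref{long}(b) for the $\psi_1$-part. For the $\psi_2$-part it follows from Lemma \ref{long}(c), with the sum over $p$ as first factor.

Write $I=\int_0^\infty P'^2$. The support of $P'$ in $[0,\infty)$ lies in $[\frac{10}{21},\frac{11}{21}]$, and $\frac1{21}<\log_qp\le\frac1{10}$. Hence
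\[
\int_0^\infty(\Delta_pP')^2=2I,\qquad\int_0^\infty(\Delta_p\Delta_{p'}P')^2\le(1+4+1)I .
\]
Also $\frac{11}{21}+\frac1{10}<\frac9{14}$ and $\sums_p1/p=\log2+o(1)$. Thus \eqref{MT2} gives
\begin{align*}
\sums_n\frac{\lambda_P(n)^2}n\mathcal N(n)\psi_2(\log_qn)&=2I\log2\int\psi_2+o(1),\\
\sums_n\frac{\lambda_P(n)^2}n\mathcal N(n)(\mathcal N(n)-1)\psi_2(\log_qn)&\le6I\log^22\int\psi_2+o(1).
\end{align*}
Insert these in \eqref{lower}, using
\[
\varpi-\tfrac12\varpi^2\ge\tfrac12\psi_1+\tfrac1{18}\big(5\mathcal N-\mathcal N(\mathcal N-1)\big)\psi_2 .
\]
Let $\psi_1,\psi_2$ approach $1$ on their intervals. Then $\int\psi_2\to\frac1{30}$, and the $\psi_2$-terms contribute at least $\frac12c_0I$, as required.
\end{proof}

\section{Cyclic products of Kloosterman sums}
We turn to Theorem \ref{bil}. Fix a unit $c$ modulo $q$. For $f\in\ell^2(\mathbb Z/q\mathbb Z)$ and units $m$, put
\[
\mathcal Uf(m)=q^{-1/2}\sums_{x\bmod q}f(x)e(c\,\ol{mx}/q).
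\]
By Plancherel's formula, $\|\mathcal U\|\le1$. For integers $u,v$, define an operator $D_{u,v}$ by
\[
\langle D_{u,v}f,f\rangle=\sums_{m\bmod q}e(um/q)\,\big|\mathcal U[f(\cdot+v)](m)\big|^2 .
\]
Then $\|D_{u,v}\|\le1$ and $D_{u,v}^*=D_{-u,v}$. For $k\ge3$ let
\[
G_q=\operatorname{Tr}\prod_{j=1}^kD_{u_j,v_j}=q^{-k}\sum_{x_1,\dots,x_k}\prod_{j=1}^kS\big(u_j,c(\ol{x_{j+1}-v_j}-\ol{x_j-v_j});q\big).
\]
Here $x_{k+1}=x_1$, and the sum runs over the residues for which all inverses exist. Clearly $|G_q|\le q$. By the Chinese Remainder Theorem, $G_q=\prod_{p^j\Vert q}G_{p^j}$, with $c$ replaced by another unit in each factor.

\begin{proposition}\label{local}
Let $p\nmid2u_1\cdots u_k$ be prime, and suppose that some $v_j$ differs modulo $p$ from all the others. Then $G_p\ll_k1$ and $G_{p^2}\ll_k1$.
\end{proposition}

By cyclic symmetry we assume that $v_1$ differs from the others.

\begin{proof}[Proof for $G_{p^2}$]
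Open the Kloosterman sums and sum over lifts of residues modulo $p$. This bounds $|G_{p^2}|$ by the number of critical points over $\mathbb F_p$ of
\begin{equation}\label{phase}
\sum_j\Big(\frac{cu_j}{a_j}+\frac{a_j}{x_{j+1}-v_j}-\frac{a_j}{x_j-v_j}\Big).
\end{equation}
The critical equations are
\[
\frac{a_j}{(x_j-v_j)^2}=\frac{a_{j-1}}{(x_j-v_{j-1})^2},\qquad\frac1{x_{j+1}-v_j}-\frac1{x_j-v_j}=\frac{cu_j}{a_j^2}.
\]
By B\'ezout's theorem, it suffices to show that any solution in the function field of a smooth projective curve over $\ol{\mathbb F}_p$ is constant.

After extending the field, choose $t_1$ with $t_1^2=a_1/(x_1-v_1)^2$. Define successively $y_j=t_j(x_j-v_j)$ and $t_{j+1}=y_j/(x_{j+1}-v_j)$. Put $z_j=(t_j,t_jx_j)$ and $\ell_j(s,t)=t-v_js$. The equations give $y_j^2=a_j$ and
\[
\ell_j(z_j)=\ell_j(z_{j+1})=y_j,\quad z_{j+1}-z_j=cu_jy_j^{-3}(1,v_j),\quad z_{k+1}=\pm z_1 .
\]
At a place of the field, use the maximum norm and put $R=\max(|z_1|,|z_2|)$. Note that $R\ge|y_1|^{-3}$. We claim that $|y_1|\le1<R$ is impossible.

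Indeed, $|\ell_j(z)|=|z|$ whenever $j\neq1$ and $|\ell_1(z)|<|z|$. Start from whichever of $z_2,z_{k+1}$ has norm $R$. By induction, all steps $z_{j+1}-z_j$ with $j\ge2$ have norm $R^{-3}$, so $|z_{k+1}-z_2|\le R^{-3}$. If $z_{k+1}=z_1$, this contradicts $|z_1-z_2|=|y_1|^{-3}\ge1$. If $z_{k+1}=-z_1$, applying $\ell_1$ gives $|y_1|\le R^{-3}$, contradicting $|y_1|\ge R^{-1/3}$.

The claim shows that $y_1$ has no zero, so it is constant. It then shows that $z_1$ has no pole. Thus $z_1$ is constant, and so is the whole solution.
\end{proof}

\begin{proof}[Proof for $G_p$]
Let $\mathcal K$ be the rank two Kloosterman sheaf, extended to $\mathbb A^1$ by direct image. It has trace function $-S(1,r;p)$ and weights at most $1$. We use the following properties \cite[4.1.1, 7.4.3, 10.4.5]{Ka1}.
\begin{enumerate}
\item[(K1)] $\mathcal K[1]$ is the Fourier transform of the extension by zero of the shifted Artin--Schreier sheaf $\mathcal L(1/x)[1]$. The sheaf $\mathcal K$ is lisse on $\mathbb G_m$ and totally wild at $\infty$. Hence $R\Gamma_c(\mathbb A^1,\mathcal K)=R\Gamma(\mathbb A^1,\mathcal K)=0$.
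\item[(K2)] Near $0$, $\mathcal K$ is an extension of $\jmath_!\Ql(-1)$ by $\Ql$, where $\jmath:\mathbb G_m\to\mathbb A^1$. So it is a successive extension of $\Ql$, $\Ql(-1)$ and the shifted skyscraper $\delta_0(-1)[-1]$.
\item[(K3)] Near $\infty$, $\mathcal K$ is geometrically induced from $\mathcal L(2\sqrt r)$ times the quadratic Kummer sheaf in $\sqrt r$.
\end{enumerate}
Since $\sqrt{1/s+a}-\sqrt{1/s}$ is regular in $\sqrt s$, (K3) shows that $\mathcal K(1/s+a)\simeq\mathcal K(1/s)$ \'etale locally along $s=0$, for any regular function $a$.

Put $r_j=cu_j((x_{j+1}-v_j)^{-1}-(x_j-v_j)^{-1})$. Let $\mathcal F$ be $\bigotimes_jr_j^*\mathcal K$ on the domain of summation, extended by zero to $(\mathbb P^1)^k$. It is supported in
\[
\mathcal X=(\mathbb P^1\setminus\{v_1\})^2\times(\mathbb P^1)^{k-2}\simeq\mathbb A^2\times(\mathbb P^1)^{k-2}.
\]
Its compactly supported Betti numbers are those of the exponential sum with phase \eqref{phase}, so they are $O_k(1)$ \cite{Ka2}. By the trace formula, it suffices to show that every $H^d_c(\mathcal X,\mathcal F)$ has weights at most $2k$. For $d\le k$ this is Deligne's theorem \cite{De1}. For $d>k$ we compare with ordinary cohomology.

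\emph{Step 1: $H^d(\mathcal X,\mathcal F)=0$ for $d>k$.} In the coordinate $1/(x-v_j)$, the transform with kernel $r_j^*\mathcal K[1]$ is additive $!$-convolution with a dilate of $\mathcal K[1]$, combined with open restrictions and extensions by zero on curves. By (K1) and the exactness of the Fourier transform \cite{Lau}, it preserves perverse sheaves.

Apply these transforms for $j=2,\dots,k$ to a skyscraper at $x_2$. The result is perverse in $x_1$. Let $\pi:\mathcal X\to\mathbb A^2$ be the projection, which is proper. It follows that $R^b\pi_*\mathcal F=0$ for $b\ge k$, and that $R^{k-1}\pi_*\mathcal F$ has finite support on each line $x_2=\text{const}$. So the support of the latter sheaf has dimension at most $1$. Artin vanishing on $\mathbb A^2$ proves the assertion.

\emph{Step 2: the boundary.} Let $\iota:\mathcal X\to(\mathbb P^1)^k$ be the inclusion. We compute the stalk of $R\iota_*\mathcal F$ at a point $\xi\notin\mathcal X$. Let $I=\{i:\xi_i=v_1\}$, which meets $\{1,2\}$. For $j\ne1$ we have $v_j\ne v_1$, and near $\xi$ the factor $r_j^*\mathcal K$ has one of two forms.
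\begin{itemize}
\item If $j$ and $j+1$ are not both in $I$, it depends only on the variables outside $I$. Indeed, if exactly one is in $I$, then either $r_j(\xi)\in\mathbb G_m$, or the other variable is at the pole and (K3) applies.
\item If both are in $I$, then by (K2) it is a successive extension of constant sheaves and of $\Ql(-1)[-1]$ on the diagonal $x_j=x_{j+1}$.
\end{itemize}
Thus $\mathcal F$ is locally a successive extension of pieces supported on intersections of these diagonals. Unless all $k-1$ diagonals are used, $x_1$ and $x_2$ remain independent coordinates, and the piece is an external product of $r_1^*\mathcal K$ with a complex in the other variables. By the K\"unneth formula \cite{De2}, such a piece contributes nothing, provided that the direct image of $r_1^*\mathcal K$ from $\mathbb A^2$ to $(\mathbb P^1)^2$ vanishes on the boundary.

In suitable coordinates on the two factors, $r_1=s_2-s_1$. Away from $(\infty,\infty)$, the vanishing follows from (K3) and total wildness. The stalk at $(\infty,\infty)$ is then the cone of $R\Gamma_c\to R\Gamma$ for $\mathcal K(s_2-s_1)$ on $\mathbb A^2$. Both complexes are zero by (K1).

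The only remaining piece occurs at $\xi=(v_1,\dots,v_1)$. It is $\Ql(1-k)[1-k]$ on the punctured line $x_1=\dots=x_k$, where $r_1=0$. Its direct image has a stalk with weights $2k-2$ and $2k$.

By Step 1 and the long exact sequence, for $d>k$ the group $H_c^d(\mathcal X,\mathcal F)$ is a quotient of the degree $d-1$ cohomology of this stalk. So its weights are at most $2k$.
\end{proof}

\section{Proof of Theorem \ref{bil}}
Fix an even integer $k\ge12/\eta$, and put
\[
J=\tilde qq^{\eta/3},\qquad V=\lceil q^{\eta/3}\rceil,\qquad U=\lceil q^{\eta/12}\rceil,\qquad\mathcal D_u=\frac1V\sum_{v=1}^VD_{u,v}.
\]

\subsection{The trace bound}
We show that the Schatten $k$-norm satisfies
\begin{equation}\label{schatten}
\|\mathcal D_u\|_k^k=\operatorname{Tr}(\mathcal D_u^*\mathcal D_u)^{k/2}\ll q^\ve\tilde qU^2\qquad(0<|u|<U).
\end{equation}
The trace is the average of $G_q$ over $1\le v_1,\dots,v_k\le V$, with $u_j=(-1)^ju$. Let $d$ be the product of the primes $p\mid q$ modulo which every $v_j$ equals another. Proposition \ref{local} and the bound $|G_{p^j}|\le p^j$ give $G_q\ll q^\ve\tilde qU^2d^2$.

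Let $g_j$ be the product of the primes dividing both $q$ and $\prod_{i<j}(v_j-v_i)$. Each $p\mid d$ divides at least $k/2$ of the $g_j$, so $d^2\le\prod_jg_j^{4/k}$. For fixed $v_1,\dots,v_{j-1}$,
\[
\frac1V\sum_{v_j\le V}g_j^{4/k}\le\sum_{g\mid q}\mu^2(g)g^{4/k}k^{\omega(g)}\Big(\frac1g+\frac1V\Big)\ll q^\ve,
\]
because $V\ge q^{4/k}$. Averaging over $v_k,v_{k-1},\dots$ in turn proves \eqref{schatten}.

\subsection{Amplification}
Assume $\|\beta\|_2=1$, and put $f(x)=q^{-1/2}\sums_{n\le X}\beta_ne(nx/q)$. The bilinear form equals $q\sums_m\alpha_m\mathcal Uf(m)$. So it suffices to show that
\[
\Lambda:=\sums_{m\le X}|\mathcal Uf(m)|^2\ll q^{-\delta}.
\]
For $\ell\le J$ coprime to $q$, let $f_\ell(x)=f(\ell x)$. Then $\mathcal Uf_\ell(\ell m)=\mathcal Uf(m)$. Since $UJX=o(q)$, we have $|U^{-1}\sum_{u=1}^Ue(um/q)|^2\gg1$ for $1\le m\le JX$. Therefore
\[
\Lambda\ll\sum_{|u|<U}\frac{U-|u|}{U^2}\langle D_{u,0}f_\ell,f_\ell\rangle .
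\]
The frequencies of $f_\ell$ lie in $[1,JX]$, so for $v\le V$,
\[
\|f_\ell(\cdot+v)-f_\ell\|_2\ll VJX/q\ll1/U .
\]
We may thus replace $D_{u,0}$ by $\mathcal D_u$ at a cost of $O(1/U)$. Let $\varrho$ be the average of the rank one operators $f_\ell f_\ell^*$ over these $\ell$, of which there are $\gg Jq^{-\ve}$. Averaging over $\ell$ gives
\[
\Lambda\ll U^{-1}+\max_{0<|u|<U}|\operatorname{Tr}(\varrho\mathcal D_u)|.
\]
Since $JX<q$, the divisor bound gives $\|\sum_\ell c_\ell f_\ell\|_2^2\ll q^\ve\sum_\ell|c_\ell|^2$ for all complex $c_\ell$. Hence $\|\varrho\|\ll q^\ve/J$, while $\varrho\ge0$ and $\operatorname{Tr}\varrho\le1$. H\"older's inequality for Schatten norms and \eqref{schatten} now yield
\[
|\operatorname{Tr}(\varrho\mathcal D_u)|\le\|\varrho\|^{1/k}\|\mathcal D_u\|_k\ll q^\ve(\tilde qU^2/J)^{1/k}\ll q^{-\eta/(6k)+\ve}.
\]
This proves Theorem \ref{bil}. \qed

\end{document}
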